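\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\RES}{\mathsf{Res}}
\newcommand{\PHP}{\mathsf{PHP}}
\newcommand{\Walk}{\mathsf{Walk}}
\newcommand{\Cheap}{\mathsf{Cheap}}
\newcommand{\Save}{\mathsf{Save}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\hgt}{ht}

\title{$\RES(s)$ and the unary encoding of the weak Pigeonhole Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the weak Pigeonhole Principle $\PHP^m_n$, in its usual \emph{unary} encoding, in
$\RES(s)$, the extension of Resolution to $s$-DNFs. For the \emph{binary} encoding, Dantchev,
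Galesi and Martin proved $\RES(s)$ lower bounds that hold for any number $m$ of pigeons. For the
unary encoding, Raz and Razborov proved such bounds in Resolution, but the published lower bounds
for $s\geq 2$ need $m$ to be close to $n$ and say nothing at $m=n^2$.

Our main result is that, for every constant $s$ and every $m>n$, refutations of $\PHP^m_n$ in
$\RES(s)$ have size $2^{\Omega((\log n)^{5/4}/(\log\log n)^{1/4})}$. Our bound remains
superpolynomial in $n$ for all $s=o((\log n/\log\log n)^{1/5})$. When $s$ is a large enough power of
$\log n$, the weak principle is known to have refutations of quasipolynomial size.

The result follows from a trade-off between size and height which applies to every formula whose
axioms cannot be falsified by fixing a few holes. The trade-off also shows that, for constant $s$
and polynomially many pigeons, $\RES(s)$ refutations of polynomial height have exponential size.
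\end{abstract}

\section{Introduction}

The Pigeonhole Principle says that $m$ pigeons cannot be placed in $n<m$ holes without a
collision. The \emph{unary encoding} $\PHP^m_n$ of its negation has a variable $v_{i,j}$ for each
pigeon $i$ and hole $j$, and the clauses
\[
\begin{array}{lll}
\bigvee_{j\in[n]} v_{i,j} & i\in[m] & \mbox{(\emph{pigeon clauses})},\\[2pt]
\overline v_{i,j}\vee\overline v_{i',j}\qquad & i\neq i'\in[m],\ j\in[n]\qquad &
\mbox{(\emph{hole clauses})}.
\end{array}
\]
In the \emph{binary encoding}, each pigeon instead names its hole by $\log n$ bits. The principle
is called \emph{weak} when $m\geq 2n$. Adding pigeons can only make it easier to refute, and the
case $m\geq n^2$ is a standard test of whether a proof system can count even very roughly.

Dantchev, Galesi and Martin \cite{DGM} proposed binary encodings as a way to approach lower
bounds for unary ones. They worked in Kraj\'{\i}\v{c}ek's system $\RES(s)$ \cite{Kra}, and
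showed that the binary Pigeonhole Principle needs size $2^{n^{1-\delta}}$ there, for $s$ up to
nearly $\sqrt{\log n}$ and for \emph{any} number of pigeons. This paper is about the same
question for the unary encoding.

For Resolution, which is $\RES(1)$, the answer is known. Haken \cite{Haken} proved an exponential
lower bound for $m=n+1$, and Buss and Tur\'an \cite{BT} extended it to $2^{\Omega(n^2/m)}$. The
case $m\geq n^2$ stayed open until Raz \cite{Raz} obtained $2^{n^{\Omega(1)}}$ for all $m$.
Razborov \cite{Razb03} improved this to $2^{\Omega(n^{1/3})}$, even for the functional
principle, and de Rezende et al.\ \cite{RNRS} carried his pseudo-width method over to sparse graphs.
For very large $m$ there are refutations of size $2^{O(\sqrt{n\log n})}$ \cite{BP}.

Much less is known for $s\geq2$. With a linear number of pigeons, exponential lower bounds were
proved by Atserias, Bonet and Esteban \cite{ABE} for $s=2$, by Segerlind, Buss and Impagliazzo
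\cite{SBI} for $s$ up to $\sqrt{\log n/\log\log n}$, and by Razborov \cite{Razb15} for $s$ up to
$\epsilon\log n/\log\log n$. These proofs apply a random partial matching. Such a matching
satisfies a term mentioning $s$ pigeons with probability at most about $(n/m)^s$, and the method
gives nothing at $m=n^2$. The recent degree--size relation of Pang \cite{Pang} has a loss of the
same kind. To our knowledge, no superpolynomial lower bound for $\PHP^{n^2}_n$ in $\RES(s)$ has
been published for any $s\geq2$; see the survey \cite{Razb02} and the recent overview in
\cite[Appendix A]{RLB}. In the other direction, Maciel, Pitassi and Woods \cite{MPW} refute the
weak principle in quasipolynomial size when $s$ is a suitable power of $\log n$.

\subsection{Contributions}

\subsubsection{Weak Pigeonhole Principle}

Our main result (Theorem \ref{thm:php}) is that, for all $s$ and all $m>n$, every $\RES(s)$
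refutation of $\PHP^m_n$ has size at least
\[
n^{\Omega\left(\left(\frac{\log n}{s^5\log\log n}\right)^{1/4}\right)},
\]
where the implied constant is absolute. This is superpolynomial for every constant $s$, and more
generally for $s=o((\log n/\log\log n)^{1/5})$. The bound also holds for the Pigeonhole Principle
on any bipartite graph, with $n$ replaced by the minimum degree of a pigeon. No expansion is
needed. For polynomially many pigeons the exponent $1/4$ improves to $1/3$ (Theorem
\ref{thm:poly}).

\subsubsection{Size versus height}

We use just one property of $\PHP^m_n$: it is \emph{wide}, meaning that a collision-free
assignment to a few holes falsifies none of its clauses. Theorem \ref{thm:tradeoff} shows that a
small $\RES(s)$ refutation of a wide formula contains a very long path. The size bounds follow
because a path cannot be longer than the refutation. Another consequence is that, for constant
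$s$ and polynomially many pigeons, refutations of any fixed polynomial height have size
$2^{n^{\Omega(1)}}$ (Theorem \ref{thm:poly}).

\subsubsection{Limits of the result}

For refutations of unrestricted height our bounds are superpolynomial but not exponential, and we
do not expect them to be tight for constant $s$. They concern the basic principle displayed
above, which is the unary principle of \cite{DGM} and \cite{Raz}. The proof gives several holes
to one pigeon and leaves other holes empty, so it does not cover the functional or the onto
variant.

\subsection{Techniques and Organization}

As in the Prover--Adversary game \cite{Pud}, Adversary walks from the empty clause towards the
axioms, holding a restriction that falsifies the current line. He can trivially take $T$ steps
while fixing $sT$ holes. We show that a strategy which takes $T$ steps and ends with $K$ holes
fixed can be turned into one which takes $n^{1/8}T$ steps and ends with only $n^{o(1)}K$ holes
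fixed. After enough iterations he reaches an axiom with fewer than $n$ holes fixed, which is
impossible.

The new strategy is recursive. It runs a lower-level strategy $b$ times, discards the
accumulated restriction, and replaces it by a cheap restriction falsifying the line it has
reached. It must therefore avoid the lines which cannot be falsified cheaply. By duality each of
these carries a well-spread distribution on its terms, which we call a \emph{test}, and Adversary
has to keep all tests alive. To do so he sets \emph{prices} on the variables before each call to
the lower level. Raising the prices of a sparse random set of variables ensures that what the
lower level falsifies can be taken to be a small set of variables plus a set of negligible cost.
The small set is handled by multiplicative weights: Adversary also raises the prices of the
variables on which the endangered tests rely most. Each hole contains few such variables, so at
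the bottom of the recursion a random matching can protect them. The factor $(m/n)^s$ of the
earlier proofs then becomes $W^s$, where $W=n^{o(1)}$ bounds the number of these variables in a
hole.

Several ingredients are borrowed. Covering sets of DNFs come from \cite{SBI}, and are also central
in \cite{DGM}. Height lower bounds by restarted walks were proved by Alekseev and Itsykson
\cite{AI} for Resolution over parities. The recursive rebuilding resembles the logarithmic method
of Bentley and Saxe \cite{BS}, and the random prices were suggested by the random thresholds of
\cite{Razb03}. We also use the primal--dual bound for weighted covers \cite{BE}, exponential
weights \cite{LW}, and the passage to a spread link familiar from sunflower arguments
\cite{ALWZ}.

Section \ref{sec:prelim} contains the preliminaries. Section \ref{sec:wide} proves the trade-off
for wide formulas, and Section \ref{sec:php} applies it to the weak Pigeonhole Principle.

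\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the logarithm to base $2$. A \emph{term} is a conjunction of at most $s$
literals, and an \emph{$s$-DNF} is a disjunction of terms. The lines of $\RES(s)$ are $s$-DNFs.
Its rules are $\wedge$-introduction and cut,
\[
\frac{\cD_1\vee\bigwedge_{j\in J_1}l_j\qquad \cD_2\vee\bigwedge_{j\in J_2}l_j}
     {\cD_1\vee\cD_2\vee\bigwedge_{j\in J_1\cup J_2}l_j},
\qquad\qquad
\frac{\cD_1\vee\bigvee_{j\in J}l_j\qquad \cD_2\vee\bigwedge_{j\in J}\neg l_j}{\cD_1\vee\cD_2},
\]
and two weakening rules, one adding a term and the other deleting literals from a term. A
\emph{refutation} of a set $\cF$ of $s$-DNFs is a derivation of the empty clause from members of
$\cF$, viewed as a DAG. Its \emph{size} is its number of lines. The \emph{height} $\hgt(\cD)$ of a
line is the length of a longest path to it from an initial line, and the height of the refutation
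is that of its empty clause.

We use two standard inequalities (see \cite{McD}). By the \emph{Chernoff bounds}, a sum $\xi$ of
independent random variables with values in $[0,B]$ satisfies
\[
\Pr[\xi\geq2a]\leq \exp(-a/3B)\ \mbox{ if }\mathbb E\xi\leq a,\qquad\quad
\Pr[\xi\leq a/2]\leq \exp(-a/8B)\ \mbox{ if }\mathbb E\xi=a.
\]
By the \emph{bounded differences inequality}, if $f$ is a function of independent random variables
and changing the $i$th of them changes $f$ by at most $d_i$, then
$\Pr[f\leq\mathbb Ef-a]\leq\exp(-2a^2/\sum_id_i^2)$.

\subsection{Restrictions and positions}

All formulas are over the variables $V=\{v_{i,j}:i\in[m],\,j\in[n]\}$. We identify hole $j$ with
the set $V_j=\{v_{i,j}:i\in[m]\}$. A \emph{restriction} is a partial assignment which, whenever it
sets a variable to $1$, sets all other variables of the same hole to $0$. Unassigned variables are
\emph{free}.

A term is \emph{dead} if it contains complementary literals, or two distinct positive literals
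from the same hole. A restriction \emph{falsifies} a term if the term is dead or has a literal
which the restriction makes false. It falsifies a DNF if it falsifies each of its terms. Hole
clauses are never falsified, and neither are the clauses $x\vee\overline x$, which may therefore
be added freely as axioms.

\begin{lemma}\label{lem:step}
If a restriction falsifies the conclusion of a rule, then after setting at most $s$ of its free
variables to $0$ it falsifies one of the premises.
\end{lemma}
\begin{proof}
For the weakening rules the premise is already falsified. In the other two cases set to $0$ the
free variables of the displayed literals $l_j$. For a cut, either all the $l_j$ are now false or
one is true, and accordingly the first or the second premise is falsified. For
$\wedge$-introduction, some $l_j$ is now false. This holds also if the new term is dead, because no
restriction makes all literals of a dead term true. The premise whose displayed term contains
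$l_j$ is falsified.
\end{proof}

Lemma \ref{lem:step} is the only fact about the rules that we use in Section \ref{sec:wide}.

Given a refutation, a \emph{position} is a pair $(\alpha,\cD)$ in which $\cD$ is a line and
$\alpha$ is a restriction falsifying it. A position $(\beta,\cD')$ is a \emph{$T$-successor} of
$(\alpha,\cD)$ if
\[
\beta\supseteq\alpha\qquad\mbox{and}\qquad \hgt(\cD')\leq\max\{0,\hgt(\cD)-T\}.
\]
The variables assigned by $\beta$ but not by $\alpha$ are \emph{new}. A $T'$-successor of a
$T$-successor is a $(T+T')$-successor.

\subsection{Covering sets}

A \emph{matching} for a restriction $\alpha$ is a set $Y$ of free variables from distinct holes.
It may use a pigeon more than once. We write $\alpha[Y]$ for the restriction that extends $\alpha$
by setting $Y$ to $1$ and the other free variables in the holes of $Y$ to $0$. Any restriction
that extends $\alpha$ and sets $Y$ to $1$ extends $\alpha[Y]$.

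A \emph{tuple} is a possibly empty set of at most $s$ variables from distinct holes. A
\emph{cover} of a family of tuples is a set of variables which meets each of them. Let $t$ be a
term not falsified by $\alpha$, and let $t^+$ and $t^-$ be the sets of free variables occurring in
$t$ positively and negatively. These sets are disjoint and $t^+$ is a tuple. Put
\[
\cH(\cD,\alpha)=\{t^+ : t \mbox{ is a term of $\cD$ not falsified by }\alpha\}.
\]
Setting the free variables of a set $C$ to $0$ extends $\alpha$ to a restriction falsifying $\cD$
if and only if $C$ is a cover of $\cH(\cD,\alpha)$.

\section{Wide formulas}\label{sec:wide}

\begin{definition}
A set $\cF$ of $s$-DNFs is \emph{$\Delta$-wide} if every restriction falsifying a member of $\cF$
assigns variables in at least $\Delta$ holes.
\end{definition}

For example, $\PHP^m_n$ is $n$-wide. Throughout this section we fix $2\leq\Delta\leq n$ and a
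$\RES(s)$ refutation $\pi$, of size $S$, of a $\Delta$-wide set. We put
\[
\ell=\lceil\log(4Smn)\rceil.
\]

\subsection{$\RES(s)$ lower bounds for wide formulas}

\begin{definition}[Property $\Walk(T,K)$]
Every position has a $T$-successor whose new variables lie in at most $K$ holes.
\end{definition}

Lemma \ref{lem:step} gives $\Walk(1,s)$, since a position at an initial line is its own successor.

\begin{corollary}\label{cor:height}
If $\Walk(T,K)$ holds and $K<\Delta$, then $\pi$ has height greater than $T$.
\end{corollary}
\begin{proof}
Otherwise, starting from the empty restriction and the empty clause, we would falsify an initial
line using at most $K$ holes.
\end{proof}

The inductive step depends on integers $b\geq2$ and $u,q\geq1$. The recursion will have $u$
levels, each calling the next one $b$ times, and random price increases will have probability
$b^{-q}$. We put
\begin{equation}\label{eq:par}
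P=b^{2u},\quad Q=\big\lceil(4^umn)^{1/q}\big\rceil,\quad w=6\ell^2b^{qs},\quad
W=ubwQ+1,\quad R=W^{s+1}\ell^{22s^2u}.
\end{equation}

\begin{lemma}[Acceleration Lemma]\label{lem:acc}
Assume $\ell\geq\max\{17,2s\}$. For every integer $K\geq PR$,
\[
\Walk(T,K)\quad\mbox{implies}\quad\Walk(b^uT,RK).
\]
\end{lemma}

We first derive the trade-off, and then spend the rest of the section proving the lemma.

\begin{theorem}\label{thm:tradeoff}
There is an absolute constant $\epsilon>0$ such that $\pi$ has height at least
$\Delta^{\epsilon\kappa-1}$, where
\[
\kappa=\left(\frac{\log^2\Delta}{s^5\,\log(mn)\,\log\ell}\right)^{1/3}.
\]
\end{theorem}
\begin{proof}
The height is at least $1$, so by taking $\epsilon$ small we may assume that $\kappa$ exceeds a
large constant. Write $\lambda=\log\Delta$ and $a=\log(mn)$, so that $\lambda\leq a\leq\ell$. We
have
\begin{equation}\label{eq:kappa}
\kappa^3s^5\log\ell=\lambda^2/a\leq\lambda,
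\end{equation}
and in particular $\ell\geq\max\{17,2s\}$. Choose
\[
B=\lceil\kappa s^2\log\ell\rceil,\qquad b=2^B,\qquad
u=\Big\lfloor\frac{\lambda}{4B}\Big\rfloor,\qquad q=\Big\lceil\sqrt{\frac{a}{sB}}\,\Big\rceil.
\]
By (\ref{eq:kappa}) and the choice of $B$,
\begin{equation}\label{eq:three}
s^2B\leq\frac{2\lambda}{\kappa^2},\qquad s\sqrt{saB}\leq\frac{\sqrt2\,\lambda}{\kappa},\qquad
s^2u\log\ell\leq\frac{\lambda}{\kappa}.
\end{equation}
The first inequality shows that $u\geq1$, and hence $\Delta^{1/8}\leq b^u\leq\Delta^{1/4}$. Since
$4^u\leq mn$, we have $\log Q\leq1+2a/q$. Since $\log u\leq\log\ell\leq B$, it follows that
$\log W=O(qsB+a/q)=O(sB+\sqrt{saB})$. Now (\ref{eq:three}) gives $\log R\leq c_0\lambda/\kappa$
for an absolute constant $c_0$.

Start from $\Walk(1,PR)$, which holds because $PR\geq s$, and apply Lemma \ref{lem:acc}
repeatedly. This gives $\Walk(b^{ui},PR^{i+1})$ for all $i\geq0$. For
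$i=\lfloor\kappa/(3c_0)\rfloor-1$ we have $PR^{i+1}\leq\Delta^{1/2}\Delta^{1/3}<\Delta$. By
Corollary \ref{cor:height}, the height exceeds
$b^{ui}\geq\Delta^{i/8}\geq\Delta^{\kappa/(24c_0)-1}$.
\end{proof}

\subsection{Prices and tests}

From now on assume $\ell\geq\max\{17,2s\}$, and put $M=2^{2\ell^2}$. There are at most
$S(mn+1)^\ell\leq M$ pairs consisting of a line and a set of at most $\ell$ variables. Also
\begin{equation}\label{eq:M}
mnM\exp(-2\ell^2)\leq\tfrac1{16}\qquad\mbox{and}\qquad \ln M+5<2\ell^2.
\end{equation}

A \emph{pricing} is a function $c:V\to\{1,b,b^2,\ldots,P\}$. The \emph{cost} of a set $C$ of
variables is
\[
\|C\|_c=\sum_{j\in[n]}\ \max_{x\in C\cap V_j}c(x),
\]
where an empty maximum is $0$. Cost is subadditive, and monotone in both $C$ and $c$. A \emph{cell}
$A$ is a maximal nonempty set of variables having the same hole and the same price $c(A)$. The
cells of one hole have distinct powers of $b$ as prices, so
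\begin{equation}\label{eq:cells}
\|C\|_c\ \leq\sum_{A\,:\,A\cap C\neq\emptyset}c(A)\ \leq\ 2\|C\|_c.
\end{equation}

For a probability distribution $\mu$ on tuples, let $\mu(C)$ be the probability that the tuple
meets $C$. We call $\mu$ a \emph{$(c,N)$-test} if
\[
\mu(C)\leq\|C\|_c/N\qquad\mbox{for all }C\subseteq V.
\]
A test is \emph{free} under $\alpha$ if the tuples in its support consist of variables free under
$\alpha$. A restriction \emph{kills} a test if it sets to $0$ some variable of every tuple in the
support.

\begin{lemma}\label{lem:dual}
If a family $\cH$ of tuples has no cover $C$ with $\|C\|_c\leq2sN$, then there is a $(c,N)$-test
supported on $\cH$.
\end{lemma}
\begin{proof}
If $\emptyset\in\cH$, take the point mass on it. Otherwise give the tuples of $\cH$ nonnegative
weights of maximum total $z$, subject to the condition that the tuples meeting any cell $A$ have
total weight at most $c(A)$. By maximality, the cells for which equality holds together cover
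$\cH$. Their prices sum to at most $sz$, so $z>2N$. After dividing the weights by $z$,
(\ref{eq:cells}) gives $\mu(C)\leq2\|C\|_c/z\leq\|C\|_c/N$.
\end{proof}

The recursion alternates between the following two properties, in which $N$ is a positive integer.

\begin{definition}[Property $\Cheap(T,c,N)$]
Every position has a $T$-successor whose set $C$ of new variables satisfies $\|C\|_c\leq N$, and in
which at most $\ell$ new variables are set to $1$.
\end{definition}

\begin{definition}[Property $\Save(T,c,N)$]
For every position $(\alpha,\cD)$ and every family of at most $M$ $(c,N)$-tests that are free under
$\alpha$, there is a $T$-successor whose restriction kills none of them.
\end{definition}

We need these properties only for the pricings which can arise after $d$ nested calls.

\begin{definition}\label{def:adm}
Let $0\leq d\leq u$. A pricing $c$ is \emph{$d$-admissible} if its values are at most $b^{2d}$ and
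there is a set $Z\subseteq V$, of \emph{guarded} variables, such that
\[
|Z\cap V_j|\leq d\cdot bwQ\ \mbox{ for all }j\qquad\mbox{and}\qquad
\sum_{x\notin Z}c(x)^q\leq4^dmn.
\]
\end{definition}

Thus each hole has fewer than $W$ guarded variables, and each unguarded variable has price at most
$Q$.

\begin{proof}[Proof of Lemma \ref{lem:acc}]
We use Lemmas \ref{lem:base}, \ref{lem:rebuild} and \ref{lem:ind} below. Put $N_u=3KQW^s$ and
$N_d=\ell^{9s^2+4}N_{d+1}$ for $d<u$. Since $K\geq PR$, all these numbers are at least
$b\ell^{6s}P$. We claim that every $d$-admissible pricing $c$ satisfies
\[
\Save(b^{u-d}T,c,N_d)\qquad\mbox{and}\qquad\Cheap(b^{u-d}T,c,\ell^{9s^2}N_d).
\]
The second property follows from the first by Lemma \ref{lem:rebuild}. The first is proved by
downward induction on $d$, using Lemma \ref{lem:base} for $d=u$ and Lemma \ref{lem:ind} for $d<u$.

The constant pricing $1$ is $0$-admissible, and under it the cost of a set is the number of holes
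it meets. Hence $\Walk(b^uT,\ell^{9s^2}N_0)$ holds. Finally, $3Q\leq W$ and
$9s^2+(9s^2+4)u\leq22s^2u$, so $\ell^{9s^2}N_0\leq RK$.
\end{proof}

\subsection{Protecting the guarded variables}

\begin{lemma}[Base Case]\label{lem:base}
Let $K\geq PR$ and $N=3KQW^s$. If $\Walk(T,K)$ holds, then $\Save(T,c,N)$ holds for every
$u$-admissible $c$.
\end{lemma}
\begin{proof}
Let $Z$ be the guarded set, and fix a position $(\alpha,\cD)$ and a family of tests. Independently
in each hole, select at most one variable: each free variable of $Z$ in the hole is selected with
probability $1/W$, and with the remaining probability, which is at least $1/W$, nothing is
selected. The selected variables form a matching $Y$ for $\alpha$.

Call a tuple of free variables \emph{intact} if its guarded variables all belong to $Y$ and
nothing was selected in the holes of its unguarded variables. This has probability at least
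$W^{-s}$. For a test $\mu$ in the family, changing the selection in hole $j$ changes the total
$\mu$-mass of the intact tuples by at most $\mu(V_j)$. We have $\mu(V_j)\leq P/N$ and
$\sum_j\mu(V_j)\leq s$. By the bounded differences inequality, this mass is below $W^{-s}/2$ with
probability at most
\[
\exp\Big(-\frac{N}{2sPW^{2s}}\Big)\leq\exp(-2\ell^2),
\]
because $N\geq3PRW^s\geq4s\ell^2PW^{2s}$. By (\ref{eq:M}) we can fix $Y$ so that the intact tuples
have mass at least $W^{-s}/2$ under every test in the family.

Apply $\Walk(T,K)$ to $(\alpha[Y],\cD)$. This gives a $T$-successor $(\beta,\cD')$ whose new
variables lie in at most $K$ holes. Let $C$ be the set of unguarded variables of these holes, so
that $\|C\|_c\leq KQ$. Under $\alpha[Y]$, the guarded variables of an intact tuple are set to $1$
and its other variables are free. So $\beta$ sets a variable of an intact tuple to $0$ only if the
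tuple meets $C$. Since $\mu(C)\leq KQ/N=W^{-s}/3$, no test is killed.
\end{proof}

\subsection{From tests to cheap restrictions}

If the lines had no negative literals, the next lemma would follow at once from Lemma
\ref{lem:dual}. A negative literal is falsified by setting a variable to $1$, and we use a random
restriction to ensure that few such variables have to be kept.

\begin{lemma}[Rebuilding Lemma]\label{lem:rebuild}
For any pricing $c$ and any $N\geq\ell^{6s}P$, $\Save(T,c,N)$ implies $\Cheap(T,c,\ell^{9s^2}N)$.
\end{lemma}
\begin{proof}
Fix a position $(\alpha,\cD_0)$, and put
\[
p=\frac1{2s},\qquad h=\ell^{2s+4},\qquad N^*=4sp^{-s}h^sN\leq2\ell^{8s^2}N.
\]
Consider the pairs $(\cD,Y)$, where $\cD$ is a line and $Y$ is a matching for $\alpha$ with
$|Y|\leq\ell$. There are at most $M$ of them. Call a pair \emph{good} if $\cH(\cD,\alpha[Y])$ has a
cover of cost at most $N^*$, and \emph{bad} otherwise.

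\medskip\noindent\emph{A random term for each bad pair.}
For a bad pair, Lemma \ref{lem:dual} gives a random term $t$ of $\cD$, not falsified by
$\alpha[Y]$, such that $t^+$ is distributed as a $(c,2p^{-s}h^sN)$-test. Here $t^+$ and $t^-$ are
taken with respect to $\alpha[Y]$. Let $\sigma=\sigma(\cD,Y)$ be an inclusion-maximal set of
variables with $\Pr[\sigma\subseteq t^-]\geq h^{-|\sigma|}$. The empty set satisfies this
inequality, and any set satisfying it has at most $s$ elements. Condition $t$ on
$\sigma\subseteq t^-$. Then
\begin{equation}\label{eq:spread}
\Pr[x\in t^-]\leq\frac1h\ \mbox{ for all }x\notin\sigma,\qquad\quad
\Pr[t^+\cap C\neq\emptyset]\leq\frac{p^s\|C\|_c}{2N}\ \mbox{ for all }C.
\end{equation}
As $N\geq hP$, each variable lies in $t^+\cup(t^-\setminus\sigma)$ with probability at most $2/h$.

A \emph{chain} for a line $\cD$ is a sequence $x_1,\ldots,x_\ell$ such that, for all $0\leq r<\ell$,
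the pair $(\cD,\{x_1,\ldots,x_r\})$ is bad and $x_{r+1}\in\sigma(\cD,\{x_1,\ldots,x_r\})$. The
variables of a chain lie in distinct holes, since $x_{r+1}$ is free under
$\alpha[\{x_1,\ldots,x_r\}]$. Each line has at most $s^\ell$ chains.

\medskip\noindent\emph{The random restriction.}
Put each free variable of $\alpha$ into a set $U$ independently with probability $p$. Let $\alpha'$
extend $\alpha$ by setting the free variables outside $U$ to $0$. The probability that $U$ contains
a chain is at most $Ss^\ell p^\ell=S2^{-\ell}\leq1/4$.

For a bad pair, call a value $t$ of its random term \emph{intact} if $t^+\subseteq U$ and
$t^-\cap U\subseteq\sigma$. Each value is intact with probability at least $p^s$. Adding a variable
$x$ to $U$ or removing it changes the total mass of the intact values by at most
$d_x=\Pr[x\in t^+\cup(t^-\setminus\sigma)]$, where $d_x\leq2/h$ and $\sum_xd_x\leq s$. So this mass
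is below $p^s/2$ with probability at most $\exp(-hp^{2s}/(4s))\leq\exp(-2\ell^2)$.

By (\ref{eq:M}) we can fix $U$ so that it contains no chain and, for every bad pair, the intact
values have mass at least $p^s/2$. By (\ref{eq:spread}), the distribution of $t^+$ conditioned on
$t$ being intact is then a $(c,N)$-test. It is free under $\alpha'$.

\medskip\noindent\emph{Finding a good pair.}
Apply $\Save(T,c,N)$ to $(\alpha',\cD_0)$ and these tests, obtaining a $T$-successor $(\beta,\cD)$.
We grow a matching $Y\subseteq U$ that $\beta$ sets to $1$, starting from $Y=\emptyset$. Suppose
that $|Y|<\ell$ and $(\cD,Y)$ is bad. Its test is not killed, so there is an intact $t$ such that
$\beta$ sets no variable of $t^+$ to $0$. The term $t$ is falsified by $\beta$ but not by
$\alpha[Y]$, and $\beta$ extends $\alpha[Y]$. Hence $\beta$ sets some $x\in t^-$ to $1$. As $\beta$
extends $\alpha'$, we have $x\in U$, and so $x\in\sigma(\cD,Y)$. Add $x$ to $Y$.

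Since $U$ contains no chain, this process stops at a good pair $(\cD,Y)$ with $|Y|<\ell$. Now
discard $\beta$, and extend $\alpha[Y]$ by setting to $0$ the free variables of a cover of
$\cH(\cD,\alpha[Y])$ of cost at most $N^*$. The result falsifies $\cD$, so it gives a $T$-successor
of $(\alpha,\cD_0)$. Its new variables have cost at most $\ell P+N^*\leq\ell^{9s^2}N$, and only
those in $Y$ are set to $1$.
\end{proof}

\subsection{From cheap restrictions to tests}

A cheap set may contain very many variables from one hole, and so may damage all tests at once.
The next lemma shows that random price increases make this $b$ times more expensive.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Let $c$ be a pricing with values at most $P/b$, let $Z\subseteq V$, and let $N$ be a positive
integer. Suppose at most $M$ families of tuples are given. Then there is a pricing $c'$, with
$c'(x)\in\{c(x),bc(x)\}$ for all $x$, such that:
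\begin{enumerate}
\item $\sum_{x\notin Z}c'(x)^q\leq4\sum_{x\notin Z}c(x)^q$;
\item every given family that has a cover $C$ with $\|C\|_{c'}\leq N$ also has a cover $X\cup E$ with
\[
|X|\leq 17swN,\qquad\|X\|_c\leq17sN,\qquad\|E\|_c\leq17sN/b.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Cells are taken with respect to $c$. For each given family $\cH$ we build a sequence
$\tau_1,\tau_2,\ldots$ of its tuples, with repetitions allowed. An occurrence of a variable in the
sequence is \emph{fresh} if it is the first occurrence of that variable, and \emph{repeated}
otherwise. At any stage, call a cell $A$
\begin{itemize}
\item \emph{open} if its variables have had $wc(A)$ repeated occurrences in total, and
\item \emph{full} if its variables have had $wbc(A)$ fresh occurrences in total.
\end{itemize}
Let $X$ be the set of variables that have occurred so far and lie in open cells, and let $E$ be
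the union of the full cells. Append any tuple of $\cH$ disjoint from $X\cup E$, and update $X$ and
$E$. Stop when there is no such tuple, or when the length reaches $L=17wN$. A tuple has at most
one variable in each cell, so a cell $A$ never gets more than $wc(A)$ repeated occurrences, nor
more than $wbc(A)$ fresh ones.

Suppose the sequence stops before length $L$. Then $X\cup E$ covers $\cH$. There are at most $sL$
occurrences in all, so $|X|\leq sL$, the prices of the open cells sum to at most $sL/w$, and those
of the full cells sum to at most $sL/(wb)$. By (\ref{eq:cells}), this cover is as required.

It remains to choose $c'$ so that no family whose sequence has length $L$ has a cover of $c'$-cost
at most $N$. Put each variable into a set $\Gamma$ independently with probability $\rho=b^{-q}$,
and let $c'=bc$ on $\Gamma$ and $c'=c$ elsewhere. Then $\mathbb E[c'(x)^q]\leq2c(x)^q$, so item 1
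fails with probability at most $1/2$.

Consider a sequence of length $L$, and let $F_i$ be the set of variables whose occurrence in
$\tau_i$ is fresh. Put $\xi_i=\rho^{-|F_i|}$ if $F_i\subseteq\Gamma$, and $\xi_i=0$ otherwise. The
sets $F_i$ are pairwise disjoint, so the $\xi_i$ are independent. They have mean $1$ and lie in
$[0,\rho^{-s}]$. We require that $\sum_i\xi_i\geq L/2$ and that, for every cell $A$,
\[
\sum_{i\,:\,(\tau_i\setminus F_i)\cap A\neq\emptyset}\xi_i\leq2wc(A),\qquad\qquad
\sum_{i\,:\,F_i\cap A\neq\emptyset}\xi_i\leq2wbc(A).
\]
By the Chernoff bounds, each requirement fails with probability at most
$\exp(-w\rho^s/3)=\exp(-2\ell^2)$. There are at most $3mnM$ requirements over all the families.
By (\ref{eq:M}) we can fix $\Gamma$ so that all of them hold, and item 1 holds too.

Let $C$ cover a family whose sequence has length $L$. If $\xi_i>0$, then either $C$ meets
$\tau_i\setminus F_i$, or $C\cap\Gamma$ meets $F_i$. Therefore, using (\ref{eq:cells}),
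\[
\frac L2\ \leq\ 2w\!\!\sum_{A\cap C\neq\emptyset}\!\!c(A)
+2wb\!\!\sum_{A\cap C\cap\Gamma\neq\emptyset}\!\!c(A)
\ \leq\ 4w\|C\|_c+4wb\|C\cap\Gamma\|_c\ \leq\ 8w\|C\|_{c'}.
\]
So $\|C\|_{c'}\geq17N/16>N$.
\end{proof}

We can now run the lower level $b$ times, at a loss that does not depend on $b$.

\begin{lemma}[Inductive Case]\label{lem:ind}
Let $d<u$ and $N\geq b\ell P$. If $\Cheap(T,c',N)$ holds for every $(d+1)$-admissible $c'$, then
$\Save(bT,c,\ell^4N)$ holds for every $d$-admissible $c$.
\end{lemma}
\begin{proof}
Let $c$ be $d$-admissible, with guarded set $Z$. Put
\[
N'=\ell^4N,\qquad\quad\theta=\frac{17sN}{N'}\leq\frac1{2\ell^2}.
\]
Fix a position $(\alpha_0,\cD_0)$ and a family of at most $M$ $(c,N')$-tests that are free under
$\alpha_0$. We may assume that the family is nonempty, since the point mass on the empty tuple is
such a test.

We play rounds $r=0,\ldots,b-1$. Round $r$ produces a $T$-successor $(\alpha_{r+1},\cD_{r+1})$ of
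$(\alpha_r,\cD_r)$, and two sets $X_r$ and $E_r$ whose union contains its new variables. At the
start of round $r$, a test $\mu$ has \emph{weight}
\[
\exp\Big(\frac1\theta\sum_{r'<r}\mu(X_{r'})\Big).
\]
Let $\bar\mu$ be the mixture of the tests in proportion to their weights. It is also a
$(c,N')$-test.

\medskip\noindent\emph{Setting the prices.}
Put
\[
Z'=Z\cup\Big\{x:\bar\mu(\{x\})\geq\frac1{bwN'}\Big\}.
\]
A tuple has at most one variable in each hole, so
$\sum_{x\in V_j\setminus Z}\bar\mu(\{x\})=\bar\mu(V_j\setminus Z)\leq Q/N'$. Hence $Z'\setminus Z$
has at most $bwQ$ variables in each hole. Let $c_1=bc$ on $Z'$ and $c_1=c$ elsewhere. Apply Lemma
\ref{lem:split} to $c_1$, $Z'$, $N$ and the families $\cH(\cD,\alpha_r[Y])$, where $\cD$ ranges over
the lines and $Y$ over the matchings for $\alpha_r$ of size at most $\ell$. The resulting pricing
$c'$ is $(d+1)$-admissible, with guarded set $Z'$. Note that $Z'$, $c_1$ and $c'$ are built anew
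from $Z$ and $c$ in each round.

\medskip\noindent\emph{Playing the round.}
Apply $\Cheap(T,c',N)$ to $(\alpha_r,\cD_r)$. This gives a $T$-successor $(\beta,\cD_{r+1})$. Let $Y$
be the set of new variables that $\beta$ sets to $1$, so $|Y|\leq\ell$. Since $\beta$ is obtained
from $\alpha_r[Y]$ by setting variables to $0$, the family $\cH(\cD_{r+1},\alpha_r[Y])$ has a cover
of $c'$-cost at most $N$. By the choice of $c'$, it has a cover $X\cup E$ with
\[
|X|\leq17swN,\qquad\|X\|_{c_1}\leq17sN,\qquad\|E\|_{c_1}\leq17sN/b.
\]
Let $\alpha_{r+1}$ extend $\alpha_r[Y]$ by setting the free variables of $X\cup E$ to $0$. It
falsifies $\cD_{r+1}$. Let $X_r=X\setminus Z'$, and let $E_r$ be the union of $E$, of $X\cap Z'$ and
of the holes of $Y$. Each of these three sets has $c$-cost at most $17sN/b$. For $X\cap Z'$ this
is because $c_1=bc$ on $Z'$, and for the holes of $Y$ it is because $\ell P\leq N/b$. Hence every
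test $\mu$ satisfies
\begin{equation}\label{eq:each}
\mu(X_r)\leq\theta\qquad\mbox{and}\qquad\mu(E_r)\leq3\theta/b.
\end{equation}
Moreover $X_r$ is disjoint from $Z'$, so
\begin{equation}\label{eq:avg}
\bar\mu(X_r)\leq\frac{|X_r|}{bwN'}\leq\frac\theta b.
\end{equation}

\medskip\noindent\emph{No test is killed.}
We have $\exp(z)\leq1+2z$ for $0\leq z\leq1$. By (\ref{eq:each}) and (\ref{eq:avg}), each round
therefore multiplies the total weight by at most $1+2\bar\mu(X_r)/\theta\leq1+2/b$. After $b$
rounds the total weight is at most $M\exp(2)$, so $\sum_r\mu(X_r)\leq\theta(\ln M+2)$ for every
test $\mu$. By (\ref{eq:each}) and (\ref{eq:M}),
\[
\mu\Big(\bigcup_{r<b}(X_r\cup E_r)\Big)\leq\theta(\ln M+5)<1.
\]
So some tuple in the support of $\mu$ is still free under $\alpha_b$. Thus $(\alpha_b,\cD_b)$ is a
$bT$-successor of $(\alpha_0,\cD_0)$ that kills no test.
\end{proof}

This completes the proofs of Lemma \ref{lem:acc} and Theorem \ref{thm:tradeoff}.

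\section{The weak Pigeonhole Principle}\label{sec:php}

For a bipartite graph $G\subseteq[m]\times[n]$, let $\PHP(G)$ be obtained from $\PHP^m_n$ by
substituting $0$ for each $v_{i,j}$ with $(i,j)\notin G$. If every pigeon has degree at least
$\Delta$, then $\PHP(G)$ is $\Delta$-wide. In that case any $\Delta$ pigeons can be placed in
distinct holes, so a refutation must use more than $\Delta$ pigeon clauses.

\begin{theorem}\label{thm:php}
There is an absolute constant $\delta>0$ such that the following holds for all $s\geq1$ and
$\Delta\geq4$. If every pigeon of $G$ has degree at least $\Delta$, then every $\RES(s)$ refutation
of $\PHP(G)$ has size at least
\[
\Delta^{\delta\left(\frac{\log\Delta}{s^5\log\log\Delta}\right)^{1/4}}.
\]
In particular, this bound holds with $\Delta=n$ for $\PHP^m_n$, for every $m>n$.
\end{theorem}
\begin{proof}
Take a refutation of size $S=\Delta^y$. Then $y>1$, and we may assume $y\leq\log\Delta$.

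We first reduce the number of variables. For each pigeon clause used in the refutation keep
$\Delta$ of its variables, and substitute $0$ for all other variables in every line. A restriction
falsifies a substituted line exactly when it falsifies the original line after the substituted
variables are reset to $0$. So Lemma \ref{lem:step} still holds for every inference, and the
initial lines still form a $\Delta$-wide set. Hence Theorem \ref{thm:tradeoff} applies. After
discarding unused pigeons and holes, we have $m\leq S$ and $\Delta\leq n\leq S\Delta\leq S^2$.

Now $\log(mn)\leq3y\log\Delta$ and $\log\ell=O(\log\log\Delta)$, so that
\[
\kappa^3=\Omega\Big(\frac{\log\Delta}{s^5\,y\,\log\log\Delta}\Big).
\]
The height is less than $S$, so Theorem \ref{thm:tradeoff} gives $\epsilon\kappa\leq y+1\leq2y$.
Therefore $y^4=\Omega(\log\Delta/(s^5\log\log\Delta))$.
\end{proof}

\subsection{Polynomially many pigeons}

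\begin{theorem}\label{thm:poly}
For every constant $a>1$ there is $\delta>0$ such that the following hold for all $s\geq1$, all
$n\geq4$ and all $n<m\leq n^a$.
\begin{enumerate}
\item Every $\RES(s)$ refutation of $\PHP^m_n$ has size at least
$n^{\delta(\log n/(s^5\log\log n))^{1/3}}$.
\item Every $\RES(s)$ refutation of $\PHP^m_n$ of height at most $n^a$ has size at least
$2^{n^{\delta/s^5}}/(8mn)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:tradeoff} with $\Delta=n$. Since $\log(mn)\leq(a+1)\log n$, we have
\[
\kappa^3\geq\frac{\log n}{(a+1)s^5\log\ell}.
\]
For item 1, write the size as $S=n^y$, where $y>1$. We may assume $y\leq\log n$, and then
$\log\ell=O_a(\log\log n)$. As before $\epsilon\kappa\leq2y$, which gives the bound. For item 2, the
bound on the height gives $\epsilon\kappa\leq a+1$, and hence
$\log\ell\geq\epsilon^3\log n/((a+1)^4s^5)$. The result follows because $2^\ell\leq8Smn$.
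\end{proof}

\end{document}
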